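# Distinguished representations over function fields come from the dual group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a split connected reductive spherical subgroup of a split reductive group $G$, and let $X=G/H$. Over a global function field, we prove that a cusp form of any level has zero $H$-period unless its Langlands parameter factors through $\check G_X\times\mathrm{SL}_2$. Over a local function field, we prove the same factorization for the semisimple parameter of every irreducible $H$-distinguished representation. Special cycles on shtukas show that the parameter fixes a point of the spectrum of the Plancherel algebra of $X$. Intersection theory on the affine Grassmannian then identifies the closed orbit in that spectrum with $\check G/\check G_X$.

## 1. Introduction

Lu and Xi [LX] study periods for $\mathrm{Sp}_{2n}\subset\mathrm{GL}_{2n+1}$ as a test of the relative Langlands conjecture. The first assertion of that conjecture ([SV], [BZSV, §14], [LX, Conjecture 1.1.1]) is that a representation with a nonzero $H$-period has a parameter that factors through $\check G_X\times\mathrm{SL}_2$. We prove this over function fields for all split connected reductive spherical subgroups.

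### 1.1. Results

Let $F$ be a global function field with constant field $\mathbb F_q$ of characteristic $p$. Put $k=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and fix $q^{1/2}\in k$. Let $H\subset G$ be split connected reductive groups over $\mathbb F_q$.

We call the pair *spherical* if it lifts to a closed embedding of reductive group schemes over the Witt ring $W(\overline{\mathbb F}_q)$ whose geometric generic fibre is a spherical pair. Every complex spherical pair with $H$ connected reductive gives such pairs in all but finitely many characteristics. The pair of [LX] is spherical in every characteristic.

Let $\check G_X\subset\check G$ be the image of the dual group of the lift [SV, KS]. It commutes with the Arthur homomorphism $\iota:\mathrm{SL}_2\to\check G$ of $X$; both are recalled in §4.1. A homomorphism $\varphi$ from a local or global Weil group to $\check G(k)$ is *$X$-distinguished* if it is conjugate to
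$$w\longmapsto\varphi_X(w)\,\iota\big(\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\big)$$
for a homomorphism $\varphi_X$ into $\check G_X(k)$.

Let $Z$ be the maximal central torus of $G$, and let $\mathbf d$ be an idele of nonzero degree. Put $\Xi=\{\lambda(\mathbf d):\lambda\in X_*(Z)\}$, and let $\Xi_H$ be the subgroup given by those $\lambda$ that factor through $H$. For any level $N$, set
$$\mathcal C_N=C_c(G(F)\Xi\backslash G(\mathbb A)/K_N,k),\qquad \mathcal P(f)=\int_{H(F)\Xi_H\backslash H(\mathbb A)}f(h)\,dh .$$

A tuple $\gamma\in W_F^r$ and a conjugation-invariant function $a$ on $\check G^r$ define an excursion operator $\mathsf E_{a,\gamma}$ on $\mathcal C_N$ [La, Xue]. V. Lafforgue decomposes the cusp forms as $\bigoplus_\varphi\mathfrak H_\varphi$, indexed by semisimple parameters $\varphi$. The only eigenvalue of $\mathsf E_{a,\gamma}$ on $\mathfrak H_\varphi$ is $a(\varphi(\gamma))$.

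**Theorem A.** *Let $(G,H)$ be spherical.*

1. *If $\mathcal P$ is nonzero on $\mathfrak H_\varphi$, then $\varphi$ is $X$-distinguished.*
2. *Let $v$ be a place of $F$ and $\pi$ an irreducible smooth representation of $G(F_v)$ with $\mathrm{Hom}_{H(F_v)}(\pi,k)\neq0$. Then its Genestier–Lafforgue parameter, which equals its Fargues–Scholze parameter [LH], is $X$-distinguished.*
3. *Let $\varphi$ be a semisimple parameter of $W_F$ that is not $X$-distinguished. Then there are $a,\gamma$ with $a(\varphi(\gamma))\ne0$ such that $\mathcal P\circ\mathsf E_{a,\gamma}=0$ on the whole of $\mathcal C_N$, for every $N$.*

Part 3 bounds the spectral support of the period on all compactly supported functions, cuspidal or not. Here are some examples.

| $G$ | $H$ | $\check G_X$ | $\iota$ |
|---|---|---|---|
| $\mathrm{GL}_{2n+1}$ | $\mathrm{Sp}_{2n}$ | $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$ | trivial |
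| $\mathrm{SO}_{2n+1}$ | $\mathrm{GL}_n$ | $\mathrm{Sp}_{2\lfloor n/2\rfloor}\times\mathrm{Sp}_{2\lceil n/2\rceil}$ | trivial |
| $E_6$ | $A_5A_1$ | $F_4$ | trivial |
| $E_8$ | $E_7A_1$ | $F_4$ | principal in $D_4$ |

The proof uses the *Plancherel algebra* $\mathcal A$ of $X$, a commutative graded $\check G$-algebra defined in §2. The local conjecture of [BZSV] predicts that $\operatorname{Spec}\mathcal A$ is a vector bundle over $\check G/\check G_X$. That conjecture is open in general; it is, for example, a hypothesis in [BFT]. We prove the part that determines the dual group.

**Theorem B.** *Let $(G,H)$ be spherical, and put $h(t)=\iota(\mathrm{diag}(t,t^{-1}))$. Then $\check G\times\mathbb G_m$ has a unique closed orbit on $\operatorname{Spec}\mathcal A$. A suitable point of this orbit has stabilizer*
$$\{(g\,h(t)^{-1},t):g\in\check G_X,\ t\in\mathbb G_m\}.$$

We do not prove the $L$-value formula of the conjecture. Our local statement concerns semisimple parameters. We use the image of the dual group in $\check G$; it is the dual group itself when generic Borel stabilizers are connected, as is assumed in [BZSV].

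### 1.2. Previous work

To my knowledge, the global assertion was known only for individual families, by methods specific to each. Examples are symplectic periods [JR], linear periods [FJ], the vanishing theorems of [AGR], and [LX]. The residue method [PWZ] relates several further periods to $L$-functions.

For general $X$, Sakellaridis [Sa] showed over $p$-adic fields that distinguished *unramified* representations have Satake parameters in a translate of the maximal torus of $\check G_X$. This gives no condition when $\check G_X$ has full rank, as in the first two rows of the table.

Gaitsgory and Nadler [GN] attached a reductive subgroup of $\check G$ to $X$ geometrically and conjectured its Weyl group. Chen and Nadler [CN] identified its root datum for symmetric varieties. Theorem B is the analogous identification for the Plancherel algebra, for all connected reductive spherical $H$. We do not use the category of [GN].

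The algebra $\mathcal A$ comes from [BFN] and [BZSV, §8]. The idea of turning its elements into special cycle classes on shtukas is due to Liu and Wang [LW, W], who applied it to derivatives of $L$-functions. We use Drinfeld's reformulation of excursion operators [LZ]. The reduction to rank one in §6 is modelled on [SV, §3].

## 2. The Plancherel algebra

In §§2–3, $H$ need not be spherical. In this section we work over an algebraically closed field in which $\ell$ is invertible.

Let $i:\mathrm{Gr}_H\to\mathrm{Gr}_G$ be the closed embedding of affine Grassmannians, and let $\omega$ be the dualizing complex of $\mathrm{Gr}_H$. Let $\mathrm{IC}_V$ be the Satake sheaf of $V\in\mathrm{Rep}(\check G)$, normalized to have weight zero, so that $H^*(\mathrm{Gr}_G,\mathrm{IC}_V)=V$ [MV]. Define
$$\mathcal A^n(V)=\mathrm{Hom}_{L^+H}(i^*\mathrm{IC}_V,\omega[n])$$
in the equivariant derived category, and put $\mathcal A(V)=\bigoplus_n\mathcal A^n(V)$. Forgetting equivariance gives a map
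$$\mathcal A^n(V)\longrightarrow H^{-n}(\mathrm{Gr}_H,i^*\mathrm{IC}_V)^*.\tag{1}$$

**Lemma 2.1.** *The space $\mathcal A^n(V)$ is finite-dimensional, and (1) is surjective. If $V$ is irreducible of highest weight $\lambda$, then $\mathcal A^n(V)=0$ unless $n\equiv\langle2\rho,\lambda\rangle\pmod 2$. For a split pair over $\mathbb F_q$, the only eigenvalue of geometric Frobenius on $\mathcal A^n(V)$ is $q^{n/2}$.*

*Proof.* Take $V$ irreducible. The support of $i^*\mathrm{IC}_V$ is a finite union of $L^+H$-orbits $O$, each an affine bundle over a flag variety. By the parity and pointwise purity theorem of Kazhdan and Lusztig, $\mathcal H^j(\mathrm{IC}_V)|_O$ is a sum of copies of $k(-j/2)$, and it vanishes unless $j\equiv\langle2\rho,\lambda\rangle$. Each copy contributes
$$H^{n+j+2\dim O}_{L^+H}(O)(j/2+\dim O)$$
to $\mathcal A^n(V)$. The equivariant cohomology of $O$ is even and of Tate type, and it surjects onto $H^*(O)$. All the resulting long exact sequences therefore break into short ones, and every claim follows. ∎

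For $\xi\in\mathcal A^n(V)$ and $\eta\in\mathcal A^{n'}(W)$, define $\xi\eta$ as the composite
$$i^*(\mathrm{IC}_V*\mathrm{IC}_W)\to i^*\mathrm{IC}_V*i^*\mathrm{IC}_W\xrightarrow{\xi*\eta}\omega*\omega[n+n']\to\omega[n+n'].$$
The first arrow is restriction to the convolution space of $H$. The last is the trace of the convolution map.

This product is associative and unital. It defines a graded $\check G$-algebra $\mathcal A$ with $\mathrm{Hom}_{\check G}(V,\mathcal A^n)=\mathcal A^n(V)$. The algebra has countable dimension, and $\mathcal A^{\check G}=H^*(BH)$.

For a $k$-point $m$ of $\operatorname{Spec}\mathcal A$ and $\xi\in\mathcal A(V)$, write $\xi_m=m\circ\xi\in V^*$. An element of $\check G$ fixes $m$ if and only if it fixes every $\xi_m$.

**Lemma 2.2.** *The algebra $\mathcal A$ is commutative. It has a $k$-point $x_0$ for which $\xi_{x_0}$ is the composite*
$$V=H^*(\mathrm{Gr}_G,\mathrm{IC}_V)\to H^*(\mathrm{Gr}_H,i^*\mathrm{IC}_V)\xrightarrow{\xi}k.$$

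*Proof.* Carry out the construction of $\xi\eta$ on the Beilinson–Drinfeld Grassmannian $\pi:\mathrm{Gr}_H^{(2)}\to\mathbb A^2$. It gives a map of sheaves $R^{-n-n'}\pi_!\,i^*\mathrm{IC}_{V\boxtimes W}\to k$. Its stalks are $\xi\eta$ on the diagonal and $\xi\otimes\eta$ off it. Composing with restriction from the constant sheaf $V\otimes W$ shows that $x_0$ is multiplicative.

A map to a constant sheaf is determined on a dense open set. So the two orders of convolution give the same map. For the equivariant statement, apply this argument to $E\times^H\mathrm{Gr}_H^{(2)}$, where $E$ is a highly connected smooth variety with a free $H$-action. By Lemma 2.1, the Koszul sign $(-1)^{nn'}$ cancels the sign in the modified commutativity constraint of [MV]. ∎

**Lemma 2.3.** *If $(G,H)$ lifts to $W(\overline{\mathbb F}_q)$, the two geometric fibres have isomorphic graded $\check G$-algebras $\mathcal A$.*

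*Proof.* The Satake sheaves and their tensor structure exist over this base and restrict to those of the fibres [RS]. Hence $\mathcal A$ is defined over the base, and restriction to either geometric fibre is an algebra homomorphism. The base is strictly henselian, so restriction is bijective on the equivariant cohomology of each orbit. The filtration in Lemma 2.1 shows that it is bijective on $\mathcal A$. ∎

Let $\mathbf G=\check G\times\mathbb G_m$ act on $\mathcal A$, with $t\in\mathbb G_m$ acting on $\mathcal A^n$ by $t^{-n}$. Then $\mathcal A^{\mathbf G}=k$.

**Lemma 2.4.** *There is a unique closed $\mathbf G$-orbit $\mathbf G/\mathbf S$ in $\operatorname{Spec}\mathcal A$. The group $\mathbf S$ is reductive, and the stabilizer of any $k$-point is conjugate into $\mathbf S$.*

*Proof.* Proper invariant ideals contain no nonzero invariants. So their sum $\mathfrak m$ is proper, and $A=\mathcal A/\mathfrak m$ has no nonzero proper invariant ideal. The algebra $A$ has a $k$-point, because $k$ is uncountable. Let $\mathbf S$ be its stabilizer.

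Choose a finitely generated invariant subalgebra $A'\subset A$ on which the point has the same stabilizer. Its orbit is dense in $\operatorname{Spec}A'$, and the ideal of the boundary generates the unit ideal of $A$. We obtain a map $\operatorname{Spec}A\to\mathbf G/\mathbf S$ of which the orbit map is a section. The orbit map is therefore a closed embedding, hence an isomorphism. By Matsushima's criterion, $\mathbf S$ is reductive.

Now let $\mathcal A'\subset\mathcal A$ be a finitely generated invariant subalgebra that surjects onto $A$. Its only invariants are the constants. Luna's slice theorem [Lu1] gives an equivariant retraction $(\operatorname{Spec}\mathcal A')_{\rm red}\to\mathbf G/\mathbf S$, which proves the last claim. ∎

## 3. Periods and excursion operators

We return to a split pair over $\mathbb F_q$. The Weil group $W_F$ acts on $\mathcal A$ through the constant field. By Lemma 2.1, $\gamma\in W_F$ acts as $|\gamma|^{1/2}\in\mathbb G_m$ times a power of the unipotent part of Frobenius. That unipotent part lies in a $\mathbb G_a$-action on the algebra $\mathcal A$ which commutes with $\mathbf G$.

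### 3.1. Special cycles

We use the following results of [La] and [Xue]. For a finite set $I$ and $W\in\mathrm{Rep}(\check G^I)$, take the degree-zero compactly supported cohomology sheaf of the stack of $G$-shtukas of level $N$, modulo $\Xi$, with Satake coefficients. This sheaf is ind-lisse away from $N$. Monodromy and the partial Frobenius maps define an action of $W_F^I$ on its geometric generic stalk $H_{I,W}$. These modules are functorial in $W$ and compatible with fusion of legs. For one leg we write $H_V$, so that $H_{\mathbf 1}=\mathcal C_N$.

**Proposition 3.1.** *For $\zeta\in\mathcal A^0(V)$ there are linear forms $z_\zeta:H_V\to k$, linear in $\zeta$ and natural in $V$, with $z_1=\mathcal P$ for a suitable Haar measure. For $\xi\in\mathcal A^n(V)$, $\eta\in\mathcal A^{-n}(W)$ and $\gamma\in W_F$, they satisfy*
$$z_{(\gamma\xi)\eta}\circ(\gamma,1)=z_{\xi\eta}\quad\text{on }H_{V\otimes W}=H_{\{1,2\},V\boxtimes W}.\tag{2}$$

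*Proof.* Restrict the legs to a dense open subset $U$ of the curve that avoids $N$ and the divisor of $\mathbf d$, and that has an étale coordinate. Bound the modifications of $G$-shtukas, and give $H$-shtukas the induced bounds.

*Finiteness.* The map $\mathrm{Sht}_H\to\mathrm{Sht}_G$ is finite by a theorem of Breutmann (see [Yun]). Level structures give finite étale covers, so they preserve finiteness.

The map $j:\mathrm{Sht}_H/\Xi_H\to\mathrm{Sht}_G/\Xi$ is also finite. To see this, let $\mathcal U\subset\mathrm{Bun}_G$ be a quasi-compact open substack, and let $\bar H$ be the image of $H$ in $G/Z$. The map $\mathrm{Bun}_{\bar H}\to\mathrm{Bun}_{G/Z}$ is of finite type, since $\bar H$ is reductive. So the $H$-bundles lying over $\Xi\,\mathcal U$ have only finitely many degrees modulo $X_*(Z\cap H)_{\mathbb Q}$. Hence only finitely many translates of $\mathcal U$, modulo $\Xi_H$, meet the image of $\mathrm{Bun}_H$.

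*Construction.* Consider iterated shtukas $\mathcal E_0\dashrightarrow\mathcal E_1\dashrightarrow{}^\tau\mathcal E_0$ with legs $x_1,x_2$. Recording the two modifications gives a smooth map $\epsilon$ to a product of two truncated local Hecke stacks [La, §2]. Its relative dimension is the dimension of the two jet groups. Therefore $\epsilon_H^*(\omega\boxtimes\omega)$ is canonically the relative dualizing complex of $\mathrm{Sht}_H$ over $U^2$. Pulling back $\xi\boxtimes\eta$ gives
$$j^*\epsilon_G^*(\mathrm{IC}_V\boxtimes\mathrm{IC}_W)\longrightarrow\omega_{\mathrm{Sht}_H/U^2}.$$

Restrict compactly supported cohomology along the finite map $j$, apply this morphism, and take the trace. This defines a map $z_{\xi,\eta}$ from the cohomology sheaf to the constant sheaf on $U^2_{\overline{\mathbb F}_q}$. The same construction with one leg defines $z_\zeta$. For $\zeta=1$ it is summation over $\mathrm{Bun}_{H,N}(\mathbb F_q)/\Xi_H$, which is $\mathcal P$.

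*Fusion.* Over the diagonal, forgetting $\mathcal E_1$ is a smooth base change of the convolution map. Trace maps are compatible with base change and composition. So $z_{\xi,\eta}$ restricts to $z_{\xi\eta}$ on the diagonal.

*Partial Frobenius.* The first partial Frobenius sends a shtuka to $\mathcal E_1\dashrightarrow{}^\tau\mathcal E_0\dashrightarrow{}^\tau\mathcal E_1$. It is a universal homeomorphism, commutes with $j$, and covers Frobenius on the first Hecke stack and the identity on the second. Off the diagonal, the two orders of the legs give the same stack and the same $z_{\xi,\eta}$.

We must check that the Frobenius structure on the first factor $\omega$ is compatible with the trace on $\mathrm{Sht}_H$. On a geometric fibre, the discrepancy is an automorphism of the dualizing complex, hence a locally constant scalar. We compute it on an open stratum, where the first modification lies in an orbit of some dimension $d$. There it is the ratio of the degree of the partial Frobenius to $q^d$.

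A fibre of the partial Frobenius consists of the modifications $\mathcal E_0$ of a given $\mathcal E_1$ at $x_1$ with prescribed Frobenius pullback. This is a fibre of Frobenius on a smooth variety of dimension $d$, so it has length $q^d$. The scalar is therefore $1$.

The second leg is treated in the same way. Thus the pairing $\mathcal A^n(V)\otimes\mathcal A^{-n}(W)\otimes H_{\{1,2\},V\boxtimes W}\to k$ is invariant under monodromy and both partial Frobenius maps. It is therefore $W_F^2$-invariant, which gives (2). ∎

### 3.2. The support theorem

**Theorem 3.2.** *Let $\Gamma$ be $W_F$ or a local Weil group $W_{F_v}\subset W_F$. Let $\varphi:\Gamma\to\check G(k)$ be a semisimple parameter such that $(\varphi,|\cdot|^{1/2})$ is not conjugate into $\mathbf S$. Then there are $\gamma\in\Gamma^r$ and $a\in k[\check G^r]^{\check G}$ such that $a(\varphi(\gamma))\neq0$ and $\mathcal P\circ\mathsf E_{a,\gamma}=0$ on every $\mathcal C_N$.*

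*Proof. Step 1: choice of $\gamma$ and $a$.* Compact $\ell$-adic Lie groups are topologically finitely generated. So we can choose $\gamma_1,\dots,\gamma_r$ such that the elements $(\varphi(\gamma_j),|\gamma_j|^{1/2})$ generate a Zariski dense subgroup of the image of $\Gamma$.

A tuple has a closed conjugacy class if and only if the algebraic group it generates is reductive [Ri]. Hence the class of our tuple is closed, and it is not in the image of $\mathbf S^r/\!/\mathbf S\to\mathbf G^r/\!/\mathbf G$. This map is finite [Vi], so its image is closed. There is therefore an invariant function $a$ with $a(\varphi(\gamma))\ne0$ and
$$a(g_1,\dots,g_r)=0\quad\text{whenever }(g_j,|\gamma_j|^{1/2})\in\mathbf S\text{ for all }j.\tag{3}$$
We show that a power of $a$ has the required property.

*Step 2: Drinfeld's module.* Write $H_V=(\mathcal M\otimes V)^{\check G}$ for a rational $\check G$-module $\mathcal M$. The action of $(\gamma_j,1)$ on $H_{V\otimes W}$ is natural in $W$. It thus comes from a $\check G$-automorphism $\gamma_{j,V}$ of $\mathcal M\otimes V$.

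Fusion with three legs shows that $\gamma_{j,V}$ and $\gamma_{j',V'}$ commute on $\mathcal M\otimes V\otimes V'$, and that $\gamma_{j,V\otimes V'}=\gamma_{j,V}\gamma_{j,V'}$. Their matrix entries therefore make $\mathcal M$ a $\check G$-equivariant module over $\mathcal R=k[\check G^r]$. Under this structure, $\gamma_{j,V}$ is the action of the universal element $g_j\in\check G(\mathcal R)$. By the definition of excursion operators, $a$ acts on $\mathcal M^{\check G}=\mathcal C_N$ as $\mathsf E_{a,\gamma}$.

*Step 3: the fixed-point ideal.* The forms $z_\zeta$ assemble into a $\mathbf G$-invariant linear form $z$ on $\mathcal M\otimes\mathcal A$, with $z(f\otimes1)=\mathcal P(f)$ for $f\in\mathcal C_N$. Let $J\subset\mathcal R\otimes\mathcal A$ be the ideal generated by
$$g_j\gamma_j\phi-\phi\qquad(\phi\in\mathcal A,\ 1\le j\le r).$$

For $u\in\mathcal M$, $v\in V$ and $w\in W$, identity (2) says that
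$$z\big((g_j\gamma_j\xi(v)-\xi(v))\cdot(u\otimes\eta(w))\big)=0.$$
Indeed, the left side is a $\check G$-invariant form on $\mathcal M\otimes V\otimes W$, and by (2) it vanishes on invariants. If the degrees of $\xi$ and $\eta$ do not add up to zero, the identity is trivial. Hence $z$ kills $J(\mathcal M\otimes\mathcal A)$.

*Step 4: the Nullstellensatz.* A $k$-point of the zero locus of $J$ is a tuple $(g_j)$ together with a point $m$ fixed by every $g_j\gamma_j$. These automorphisms come from elements of $\mathbf G\times\mathbb G_a$. Let $Q$ be a Levi factor of the algebraic group they generate. Then $Q\subset\mathbf G$ and $Q$ fixes $m$. By Lemma 2.4, $Q$ is conjugate into $\mathbf S$.

Projecting the tuple to $Q$ changes neither its $\mathbb G_m$-components nor the values of invariant functions [Ri]. So (3) gives $a(g_1,\dots,g_r)=0$.

The Nullstellensatz holds for algebras of countable dimension over $k$. Hence $a^e\in J$ for some $e$, which does not depend on $N$. Then $\mathcal P(\mathsf E_{a^e,\gamma}f)=z(a^ef\otimes1)=0$. ∎

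### 3.3. Theorem B implies Theorem A

By Theorem B, a parameter $\varphi$ is $X$-distinguished exactly when $(\varphi,|\cdot|^{1/2})$ is conjugate into $\mathbf S$. Here we use the Weyl element of $\iota(\mathrm{SL}_2)$ to exchange $h$ and $h^{-1}$. So part 3 is Theorem 3.2. Part 1 follows, since $\mathsf E_{a,\gamma}$ is invertible on $\mathfrak H_\varphi$ when $a(\varphi(\gamma))\ne0$.

For part 2, suppose that the parameter $\varphi_\pi$ is not $X$-distinguished. Take $a,\gamma$ from Theorem 3.2 with $\Gamma=W_{F_v}$. By [GL, Théorèmes 0.1 and 1.1(v), Remarque 1.2], there is an element $\mathfrak z$ of the Bernstein centre of $G(F_v)$ that acts on every $\mathcal C_N$ as $\mathsf E_{a,\gamma}$. It acts on $\pi$ by the nonzero scalar $a(\varphi_\pi(\gamma))$.

Choose $\mathbf d$ supported at a single place other than $v$. For $\phi\in C_c^\infty(G(F_v))$ and a compact open subgroup $K^v\subset G(\mathbb A^v)$, put
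$$f_\phi(g)=\sum_{\delta\in G(F)\Xi}(\phi\otimes1_{K^v})(\delta g).$$
Its period is a finite sum over $\delta\in G(F)\Xi/H(F)\Xi_H$ of integrals over $\delta H(\mathbb A)$. If the class of $\delta$ is nontrivial, its component away from $v$ does not lie in $H(\mathbb A^v)$. So for small $K^v$ only the trivial class contributes, and $\mathcal P(f_\phi)$ is a nonzero multiple of $\int_{H(F_v)}\phi$.

Now $\mathcal P(f_{\mathfrak z\phi})=\mathcal P(\mathsf E_{a,\gamma}f_\phi)=0$. Applying this to all left translates of $\phi$, we find that $\mathfrak z\phi$ has zero image in $C_c^\infty(G(F_v)/H(F_v))$.

Let $\lambda\ne0$ be an $H(F_v)$-invariant form on $\pi$, and choose $u\in\pi$ with $\lambda(u)\neq0$. The nonzero distribution $D(\phi)=\int\phi(g)\lambda(g^{-1}u)\,dg$ factors through $C_c^\infty(G(F_v)/H(F_v))$. Hence $0=D(\mathfrak z\phi)=a(\varphi_\pi(\gamma))D(\phi)$ for all $\phi$, a contradiction. ∎

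## 4. The closed orbit and its maximal torus

It remains to prove Theorem B. By Lemma 2.3 we may work over $\mathbb C$. Put $\mathcal O=\mathbb C[[t]]$ and $\mathcal K=\mathbb C((t))$, and fix a rational Weyl-invariant inner product on cocharacters.

### 4.1. Standard facts

**Spherical varieties** ([BLV], [Ti]). Choose a Borel subgroup $B^-$ with $B^-H$ open in $G$; its roots are the negative roots. Let $U^-$ be its unipotent radical and $P^-$ the left stabilizer of $B^-H$.

Let $\Lambda^+$ be the set of highest weights $\chi$ of irreducible $G$-modules containing an $H$-fixed vector $v_\chi\ne0$. We normalize $v_\chi$ to have highest-weight coordinate $1$. The highest-weight coordinate $f_\chi(g)$ of $gv_\chi$ equals $\chi(b)$ on $bH$, for $b\in B^-$. Some $f_\chi$ vanishes on the whole complement of $B^-H$.

There is a Levi subgroup $M\subset P^-$, with a maximal torus $T\subset M\cap B^-$, having the following properties.

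* **(S1)** We have $P^-\cap H=M\cap H\supset[M,M]$. The cocharacters of $T\cap H$ form the annihilator $\Lambda^\perp$ of $\Lambda^+$. The coroots in $\Lambda^\perp$ are those of $M$.
* **(S2)** Let $\mathfrak a=(X_*(T)/\Lambda^\perp)\otimes\mathbb Q$, with projection $\nu\mapsto\bar\nu$. The valuation cone $\mathcal V\subset\mathfrak a$ is cut out by the inequalities $\sigma\ge0$, for $\sigma$ in the set $\Sigma$ of spherical roots. If $\theta\in X_*(T)$ and $\bar\theta\in\mathcal V$, the arc $t^{-\theta}H$ defines the invariant valuation $\bar\theta$. Explicitly, $t^{-\theta}v_\chi$ has pole order $\langle\chi,\theta\rangle$.

We take spherical roots to be primitive in the root lattice. They are sums of positive roots, and distinct ones have nonpositive inner product.

Write $\bar\nu\preceq\bar\nu'$ if $\langle\chi,\nu\rangle\le\langle\chi,\nu'\rangle$ for all $\chi\in\Lambda^+$. This is a partial order on $\mathfrak a$. Positive coroots outside $M$ are $\succ0$.

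**The dual group** ([KS]). Let $\check A\subset\check T$ be the subtorus with character lattice $X_*(T)/\Lambda^\perp$. Its centralizer in $\check G$ is $\check M$.

Each $\sigma\in\Sigma$ is either a root or the sum of two canonical strongly orthogonal positive roots. Let $\sigma^\wedge$ be the corresponding set of one or two coroots. Its members agree on $\check A$. The sets $\sigma^\wedge$ are disjoint, and their union is linearly independent.

Call an $\mathfrak{sl}_2$-triple $(e,\sigma,f)$ in $\check{\mathfrak g}$ *adapted* if $e$ is a sum of nonzero root vectors, one for each member of $\sigma^\wedge$. Then $\check G_X$ is generated by $\check A$ and one adapted $\mathrm{SL}_2$ for each $\sigma$. All choices are $\check T$-conjugate.

The group $\check G_X$ is connected reductive, with maximal torus $\check A$ and simple coroots $\Sigma$. Its Weyl group $W_X$ has fundamental domain $\mathcal V$. It commutes with a principal $\iota:\mathrm{SL}_2\to\check M$ whose cocharacter is $h=2\rho_M$.

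**The Satake equivalence** ([MV], [YZ]). Put $\mathcal T_\nu=U^-(\mathcal K)t^\nu$ and $\mathrm{Gr}^\mu=G(\mathcal O)t^\mu$. Write $V_\mu$ for the irreducible $\check G$-module with extremal weight $\mu$, and $x_+=\max(x,0)$.

* **(G1)** We have $\overline{\mathcal T_\nu}=\bigcup_{\nu'\ge\nu}\mathcal T_{\nu'}$. The weight space $V(\nu)$ lies in degree $\langle2\rho,\nu\rangle$ and equals $H^*_{\mathcal T_\nu}(\mathrm{IC}_V)$. The classes supported on $\overline{\mathcal T_\nu}$ form $\bigoplus_{\nu'\ge\nu}V(\nu')$.
* **(G2)** If $\mathcal T_\nu$ meets $\overline{\mathrm{Gr}^\mu}$, then $|\nu|\le|\mu|$. The set $\mathcal T_\mu\cap\overline{\mathrm{Gr}^\mu}$ is an affine space in $\mathrm{Gr}^\mu$, of codimension $\sum_{\alpha>0}\langle\alpha,\mu\rangle_+$.
* **(G3)** (Ginzburg) A nonzero primitive class of positive degree in $H^*(\mathrm{Gr}_G)$ acts on all $V$ through a nonzero nilpotent element of $\check{\mathfrak g}$. The Chern class of a determinant line bundle acts as a sum of nonzero simple root vectors, one for each simple root.

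### 4.2. Two lemmas

**Lemma 4.1.** *Let $\theta\in X_*(T)$ with $\bar\theta\in\mathcal V$. If $\overline{H(\mathcal K)t^\theta}$ meets $\overline{\mathcal T_\nu}$, then $\bar\nu\preceq\bar\theta$. If $\bar\nu=\bar\theta$, the intersection lies in the union of those $\mathcal T_{\nu'}$ for which $\nu'-\nu$ is a sum of positive coroots of $M$.*

*Proof.* The pole order of $g^{-1}v_\chi$ is an $H(\mathcal K)$-invariant function of $gG(\mathcal O)$, and it can only drop under specialization. By (S2) it is at most $\langle\chi,\theta\rangle$ on $\overline{H(\mathcal K)t^\theta}$. On $\mathcal T_{\nu'}$, the highest-weight coordinate shows that it is at least $\langle\chi,\nu'\rangle$. So a point of the intersection lies in some $\mathcal T_{\nu'}$ with $\nu'\ge\nu$ and $\bar\nu'\preceq\bar\theta$. Both claims follow. ∎

The next lemma uses the lifting of cycle classes to intersection cohomology, which is due to Barthel, Brasselet, Fieseler, Gabber and Kaup.

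**Lemma 4.2.** *Let $Y$ be an irreducible projective variety with a smooth dense open subset $Y^\circ$. Let $C,R$ be irreducible closed subvarieties with $\dim C+\dim R\ge\dim Y$. Suppose that $C\cap R$ is a nonempty finite subset of $Y^\circ$. Then some class in $H^*(Y,\mathrm{IC}_Y)$ of degree $\dim Y-2\dim R$ is supported on $R$ and has nonzero restriction to $C$.*

*Proof.* Since the intersection is finite, nonempty and in $Y^\circ$, the dimensions are complementary. Put $j=2\dim C-\dim Y$.

The line $H^j_c(C\cap Y^\circ,\mathrm{IC}_Y)$ has weight $j$, whereas $H^{j-1}(C\setminus Y^\circ,\mathrm{IC}_Y)$ has weights at most $j-1$. So this line injects into $H^j(C,\mathrm{IC}_Y)$. The dual statement for $R$ says that the cycle class of $R\cap Y^\circ$ extends to $H^j_R(Y,\mathrm{IC}_Y)$.

The restriction of this extension to $C$ is supported on $C\cap R$. It therefore lies in the line above, where it equals the intersection number of $C$ and $R$ in $Y^\circ$. That number is positive. ∎

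### 4.3. A point of the closed orbit

By Lemma 4.1 with $\theta=0$, the form $\xi_{x_0}$ vanishes on $V(\nu)$ unless $\bar\nu\preceq0$. Let $\xi_{m_0}$ be $\xi_{x_0}$ composed with the projection $V\to V^{\check A}$. If $\bar\nu,\bar\nu'\preceq0$ add up to zero, then both vanish. Hence these forms are again multiplicative, and they define a point $m_0\in\operatorname{Spec}\mathcal A$.

Let $S$ be the stabilizer of $m_0$ in $\check G$. It depends only on the conjugacy class of $H$, since $G$ acts trivially on $H^*(\mathrm{Gr}_G,\mathrm{IC}_V)$.

**Proposition 4.3.**

1. *For every $M$-dominant $\mu\in\Lambda^\perp$, there is $\xi\in\mathcal A(V_\mu)$ with $\xi_{m_0}\ne0$ on $V_\mu(\mu)$.*
2. *The point $m_0$ lies in the closed orbit. Its stabilizer in $\mathbf G$ is $\mathbf S=S\cdot\{(h(t)^{-1},t)\}$.*
3. *The group $S$ is reductive, $\check A$ is its own centralizer in $S$, and $h$ centralizes $S^\circ$.*

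*Proof.* (1) By (S1), as a module over $(T\cap H)^\circ$ we have
$$\mathfrak h\cong(\mathfrak m\cap\mathfrak h)\oplus\mathfrak g/\mathfrak p^-.\tag{4}$$
So $C=\overline{H(\mathcal O)t^\mu}$ has dimension $\sum_{\alpha>0}\langle\alpha,\mu\rangle_+$.

A point of $C\cap\overline{\mathcal T_\mu}$ lies in some $\mathcal T_{\mu'}$ with $|\mu'|\le|\mu|$ and with $\mu'-\mu$ a sum of positive coroots of $M$. Since $\mu$ is $M$-dominant, $\mu'=\mu$. Thus $C\cap\overline{\mathcal T_\mu}$ is a projective subvariety of an affine space. It is finite and contains $t^\mu$.

Apply Lemma 4.2 with $Y=\overline{\mathrm{Gr}^\mu}$ and $R=\overline{\mathcal T_\mu\cap Y}$. It shows that $V_\mu(\mu)$ restricts nontrivially to $\mathrm{Gr}_H$. The surjectivity of (1) gives $\xi$.

(2) Let $\Omega\subset\Lambda^\perp$ be the set of weights $\nu$ such that some $\xi_{m_0}$ is nonzero on $V(\nu)$. It is closed under addition, and it contains every $M$-dominant $\mu\in\Lambda^\perp$.

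For such a $\mu$, let $\mu'$ be the $M$-antidominant conjugate and put $j=\langle\rho,\mu-\mu'\rangle$. By (G3), $c_1^j$ maps $V_\mu(\mu')$ onto $V_\mu(\mu)$ modulo weights $\succ0$, and $\xi_{x_0}$ kills those weights. The form $\xi\circ c_1^j$ shows that $\mu'\in\Omega$. Every element of $\Lambda^\perp$ is the sum of an $M$-dominant and an $M$-antidominant element, so $\Omega=\Lambda^\perp$.

The closure of $\check Tm_0$ is $\operatorname{Spec}k[\Omega]$. So this orbit is closed, and $S\cap\check T=\check A$.

For degree reasons, $m_0$ is also fixed by $(2\rho(t)^{-1},t)$. These elements and $\check A$ generate a torus $\mathbf T$ whose centralizer in $\mathbf G$ is $\check T\times\mathbb G_m=\check T\cdot\mathbf T$. By Luna's criterion [Lu2], the orbit of a $\mathbf T$-fixed point is closed if its orbit under the centralizer of $\mathbf T$ is closed. Applying this to all large finitely generated invariant subalgebras of $\mathcal A$ shows that $\mathbf Gm_0$ is closed.

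Finally, $H$ is unimodular, so (4) shows that $2\rho-2\rho_M$ vanishes on $\Lambda^\perp$. It is thus a cocharacter of $\check A$, which gives the stated form of $\mathbf S$.

(3) The torus $\mathbf T$ is its own centralizer in the reductive group $\mathbf S$. So the normal subgroup $S$ is reductive, with maximal torus $\check A$.

Let $e,f$ be opposite root vectors of $S^\circ$. They are eigenvectors of $h$. We have $[e,f]\in\operatorname{Lie}\check A\subset\mathfrak z(\check{\mathfrak m})$ and $h\in[\check{\mathfrak m},\check{\mathfrak m}]$. For the trace form of a faithful representation, this gives $0=(h,[e,f])=([h,e],f)$. Since $(e,f)\ne0$, we get $[h,e]=0$. So $h$ centralizes $S^\circ$.

If $s\in S\cap\check M$, the commutators of $s$ with $h(t)$ form a connected subset of the finite group $\check A\cap[\check M,\check M]$. So $s$ centralizes $h$, which is regular in $\check M$. Hence $s\in S\cap\check T=\check A$. ∎

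## 5. An upper bound for the Weyl group

**Proposition 5.1.** *Let $w\in\mathrm{GL}(\mathfrak a)$ be induced by an element of $S$ that normalizes $\check A$. Then $w\bar\theta\preceq\bar\theta$ for all $\bar\theta\in\mathcal V$.*

*Proof.* After scaling, lift $\bar\theta$ to a cocharacter $\theta$ that is central in $M$. It suffices to construct a representation of $S$ in which $\bar\theta$ is a weight and all weights are $\preceq\bar\theta$. Put $d=\sum_{\alpha>0}|\langle\alpha,\theta\rangle|$.

*Step 1: transversality.* Let $H_\theta=H(\mathcal K)\cap t^\theta G(\mathcal O)t^{-\theta}$, with Lie algebra $\mathfrak h_\theta$. In particular $\mathfrak h_0=\mathfrak h(\mathcal O)$. Let $\mathfrak h'\subset\mathfrak g$ be the reduction of $\mathrm{Ad}(t^{-\theta})\mathfrak h_\theta$ modulo $t$. It has dimension $\dim\mathfrak h$.

By (S2), the vector $t^{\langle\chi,\theta\rangle}t^{-\theta}v_\chi$ is integral. Its reduction $v'_\chi$ has highest-weight coordinate $1$ and is killed by $\mathfrak h'$. So every $\chi\in\Lambda^+$ vanishes on $\mathfrak h'\cap\mathfrak p^-$, and this subalgebra projects into $\mathfrak m\cap\mathfrak h$.

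This projection is injective. Indeed, for generic $\chi$, no nonzero element of the nilradical of $\mathfrak p^-$ kills the highest-weight vector. By taking leading terms, none kills $v'_\chi$.

Hence $\dim(\mathfrak h'\cap\mathfrak p^-)\le\dim(\mathfrak h\cap\mathfrak p^-)$, and so $\mathfrak h'+\mathfrak p^-=\mathfrak g$. By Nakayama's lemma, $\mathfrak h_\theta$ maps onto $\mathrm{Ad}(t^\theta)(\mathfrak g/\mathfrak p^-)(\mathcal O)$. Also $\mathfrak h_0$ maps onto $(\mathfrak g/\mathfrak p^-)(\mathcal O)$. Comparing these two lattices gives
$$\dim H(\mathcal O)t^\theta+\dim H_\theta t^0=\dim\frac{\mathfrak h_0+\mathfrak h_\theta}{\mathfrak h_\theta}+\dim\frac{\mathfrak h_0+\mathfrak h_\theta}{\mathfrak h_0}\ \ge\ d.\tag{5}$$

*Step 2: two cycles.* Let $Y=\overline{\mathrm{Gr}^\theta}\,\tilde\times\,\overline{\mathrm{Gr}^{-\theta}}$ be the convolution variety, viewed as a set of pairs $(y_1,y_2)\in\mathrm{Gr}_G^2$. It has dimension $2d$, and its intersection cohomology is $V_\theta\otimes V_{-\theta}$. Let $Y^\circ$ be its open stratum. Define
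$$C=\overline{\{(gt^\theta,\,gg't^0):g\in H(\mathcal O),\ g'\in H_\theta^\circ\}},\qquad R^\circ=Y\cap(\mathcal T_\theta\times\mathcal T_0).$$
By (5), $\dim C\ge d$. By (G2), $R^\circ$ is an affine bundle over an affine space. It has dimension $d$ and lies in $Y^\circ$. Let $R$ be its closure.

Let $(y_1,y_2)\in C\cap R$. By Lemma 4.1, $y_1\in\mathcal T_{\theta+\beta_1}$ and $y_2\in\mathcal T_{\beta_2}$, where $\beta_1,\beta_2$ are sums of coroots of $M$. These are orthogonal to $\theta$. By (G2), we have $|\theta+\beta_1|\le|\theta|$ and $|\beta_2-\beta_1-\theta|\le|\theta|$. So $\beta_1=\beta_2=0$.

Thus the projective variety $C\cap R$ lies in the affine variety $R^\circ$, and it is finite. It contains $(t^\theta,t^0)$.

*Step 3: the representation.* Lemma 4.2 gives a class $v\in V_\theta\otimes V_{-\theta}$ of degree zero, supported on $R$, whose restriction to $C$ is nonzero. Choose a linear form on $H^0(C,\mathrm{IC}_Y)$ that is nonzero on $v$. Since $y_2\in\mathrm{Gr}_H$ on $C$, this form defines a form on $H^0(\mathrm{Gr}_H,i^*\mathrm{IC}_{V_\theta\otimes V_{-\theta}})$. Lift it to $\xi\in\mathcal A^0(V_\theta\otimes V_{-\theta})$.

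The Künneth isomorphism $H^*(\mathcal F\,\tilde\boxtimes\,\mathrm{IC}_W)=H^*(\mathcal F)\otimes W$ is obtained by moving the second modification away from the first. It is therefore natural in an arbitrary complex $\mathcal F$. So the classes supported on $\{y_1\in\overline{\mathcal T_\nu}\}$ form $\bigoplus_{\nu'\ge\nu}V_\theta(\nu')\otimes V_{-\theta}$. This has two consequences.

* By Lemma 4.1, $\xi_{x_0}$ vanishes on $V_\theta(\nu)\otimes V_{-\theta}$ unless $\bar\nu\preceq\bar\theta$. The same then holds for $\xi_{m_0}$.
* The class $v$ lies in $\bigoplus_{\nu\ge\theta}V_\theta(\nu)\otimes V_{-\theta}$.

Moreover, $v$ has degree zero and is supported on $\{y_2\in\overline{\mathcal T_0}\}$. So it has total weight zero, and $\xi_{m_0}(v)=\xi_{x_0}(v)\ne0$.

Now $\xi_{m_0}$ is an $S$-invariant bilinear form. The quotient of $V_\theta$ by its left kernel is a representation of $S$. All its weights are $\preceq\bar\theta$, and one of them is also $\succeq\bar\theta$, hence equal to $\bar\theta$. ∎

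## 6. The root subgroups

### 6.1. Rank one

**Lemma 6.1.** *Suppose that $X$ has rank one, $\Sigma=\{\sigma\}$, and $H\supset Z(G)^\circ$. Then $\operatorname{Lie}S$ is spanned by an adapted triple for $\sigma$.*

*Proof.* The degrees of a basis of the primitive classes in $H^*(G,\mathbb Q)$ add up to $\dim G$, and likewise for $H$. So some nonzero homogeneous primitive class restricts to zero on $H$. Its degree is at least $3$, because $H\supset Z(G)^\circ$. Its loop suspension is a nonzero primitive class of positive degree on $\mathrm{Gr}_G\simeq\Omega G$ that vanishes on $\mathrm{Gr}_H$.

By (G3), a nontrivial unipotent element of $\check G$ therefore fixes $x_0$. By Lemma 2.4, $S$ contains a nontrivial unipotent element. Since $S$ has rank one, $\operatorname{Lie}S$ is spanned by an $\mathfrak{sl}_2$-triple $(e,c\sigma,f)$ with $c>0$.

This triple and the adapted triples lie in the Lie algebra of the Levi subgroup $\check G_h=Z_{\check G}(h)$. The centralizer of $\sigma$ in $\check G_h$ is $\check M\cap\check G_h=\check T$. Choose simple roots of $\check G_h$ that are positive on $\sigma$. By Dynkin's theorem, both $\sigma$ and $c\sigma$ take values in $\{1,2\}$ on them. So $c\in\{\frac12,1,2\}$. Since $\sigma$ is primitive in the root lattice of $G$, we have $c\neq\frac12$.

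Suppose that $c=2$. Then our triple is principal in $\check G_h$, and the weighted Dynkin diagram of an adapted triple has all labels equal to $1$. By the classification of nilpotent orbits, this happens only for simple factors of type $A_{2m}$, with Jordan type $(m+1,m)$. An adapted nilpotent is a sum of at most two root vectors, so its rank $2m-1$ is at most $2$. Thus all simple factors have type $A_2$.

Let $\alpha^\vee,\beta^\vee$ be the simple roots of one factor. Then $\alpha^\vee-\beta^\vee\in\Lambda^\perp$. Let $\mu_0\in\Lambda^\perp$ correspond, under the inner product, to a large multiple of $\rho_M$. It is orthogonal to the roots of $\check G_h$, and $\mu=\mu_0+\alpha^\vee-\beta^\vee$ is $M$-dominant.

The $\check G_h$-module generated by $V_\mu(\mu)$ is the symmetric cube of a three-dimensional representation of the chosen factor. The other simple factors act on it trivially. Under the principal $\mathrm{SL}_2$ it decomposes as $\mathrm{Sym}^6\oplus\mathrm{Sym}^2$, so it has no nonzero invariant linear form. This contradicts Proposition 4.3(1).

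So $c=1$. By Malcev's theorem, triples with the same semisimple element are conjugate under its centralizer, which in $\check G_h$ is $\check T$. Hence our triple is adapted. ∎

### 6.2. Reduction to rank one

We return to general $X$ and fix $\sigma\in\Sigma$. Recall that a *colour* is a $B^-$-stable prime divisor of $X$.

**Lemma 6.2.** *There is a union of colours $D$, with stabilizer $Q\supset P^-$ and standard Levi subgroup $L$, and a $Q$-equivariant map*
$$X\setminus D\to L/H'$$
*that preserves base points. Here $H'$ is reductive and contains $Z(L)$, and $L/H'^\circ$ is spherical of rank one with spherical root $\sigma$.*

*Proof.* For some $n>0$ there is a rational function $f_{n\sigma}$ on $X$ with $f_{n\sigma}(bH)=(n\sigma)(b)$ for $b\in B^-$. Let $D$ be the support of its polar divisor, which may be empty.

We first show that $L$ contains the support of $\sigma$. By Akhiezer's list [KS, Table 1], we have $\langle\sigma,\alpha^\vee\rangle\ge0$ for every simple root $\alpha$ in that support, unless $\sigma$ is the root $\alpha_1+\alpha_2$ of $G_2$. This exception does not occur for reductive $H$. Indeed, by the classification of Krämer, Brion and Mikityuk [Ti, §10], the indecomposable pairs with a factor $G_2$ in $G$ are $G_2/G_2$, $G_2/\mathrm{SL}_3$, $G_2/\mathrm{SO}_4$ and $(G_2\times G_2)/G_2$. None of them has this spherical root.

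Let $\alpha$ lie in the support of $\sigma$. Luna's axioms [Lu3] leave two possibilities for a colour moved by $\alpha$.

* It is the only such colour. Then the order of $f_{n\sigma}$ along it is a positive multiple of $\langle\sigma,\alpha^\vee\rangle$.
* There are two such colours, and the two orders add up to $n\langle\sigma,\alpha^\vee\rangle$. Both are positive if $\sigma=\alpha$. Otherwise both are nonpositive, hence zero.

In neither case is the colour a pole. So $\alpha$ is a root of $L$.

By the local structure theorem, $X\setminus D\cong R_uQ\times X_L$, where $X_L$ is an affine spherical $L$-variety. Its spherical roots are the elements of $\Sigma$ supported in $L$ [Kn]. The function $f_{n\sigma}$ is regular on $X_L$, so $\sigma$ is $L$-dominant. Distinct spherical roots have nonpositive inner product, so $\sigma$ is orthogonal to the other spherical roots of $X_L$.

Let $\mathbb C[Y]\subset\mathbb C[X_L]$ be generated by the $L$-translates of $f_{n\sigma}$. Its highest weights have the form $c\sigma-\tau$, where $\tau$ is a nonnegative combination of the other spherical roots of $X_L$. Dominance gives $0\le(c\sigma-\tau,\tau)=-|\tau|^2$, so $\tau=0$. Thus $Y$ has rank one, and $Z(L)$ acts trivially on it.

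If $Y$ had a non-open orbit, some invariant valuation of $\mathbb C(Y)$ would be positive on $f_{n\sigma}$. It would extend to an invariant valuation of $\mathbb C(X_L)$. This is impossible, because $\sigma$ is a spherical root of $X_L$.

So $Y=L/H'$, where $H'$ stabilizes the image of the base point. The group $H'$ is reductive by Matsushima's criterion. It is proper and contains $Z(L)$, so it cannot contain a maximal unipotent subgroup of $L$. Hence $L/H'^\circ$ has a spherical root, which must be $\sigma$. ∎

**Proposition 6.3.** *The group $S$ contains an adapted $\mathrm{SL}_2$ for $\sigma$.*

*Proof.* Let $x_0',m_0'$ be the points attached to the pair $(L,H'^\circ)$. By Lemma 6.1, an adapted $\mathrm{SL}_2$ for $\sigma$ fixes $m_0'$. This subgroup is normalized by $\check A$. It therefore suffices to prove the following claim.

*For every $\xi\in\mathcal A(V)$, there is an element $\xi'$ of the corresponding space for $(L,H'^\circ)$ and $V|_{\check L}$ such that $\xi'_{x_0'}=\xi_{x_0}$ on $V^{\check A}$.*

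Indeed, $\xi_{m_0}$ is then the $\check A$-invariant component of $\xi'_{m_0'}$. The forms fixed by our $\mathrm{SL}_2$ make up an $\check A$-stable space, so this space contains $\xi_{m_0}$.

To prove the claim, choose $f\in\mathbb C[G]$ whose zero set is the preimage of $D$, with $f(1)=1$. There are characters $\varpi$ of $Q$ and $\psi$ of $H$ such that $f(xgx')=\varpi(x)\psi(x')f(g)$ for $x\in Q$ and $x'\in H$. Since $Q$ is the full stabilizer of $D$, the character $\varpi$ is positive on every positive coroot outside $L$.

Consider the maps $\mathrm{Gr}_G\xleftarrow{\,\mathsf p\,}\mathrm{Gr}_Q\xrightarrow{\,\mathsf q\,}\mathrm{Gr}_L$. Write a point $y\in\mathrm{Gr}_H$ as $xG(\mathcal O)=x'G(\mathcal O)$, with $x\in Q(\mathcal K)$ and $x'\in H(\mathcal K)$. Put
$$n(y)=\operatorname{val}f(x^{-1}x')=\operatorname{val}\psi(x')-\operatorname{val}\varpi(x)\ \ge0.$$
For a component $\mathrm{Gr}_Q^c$ of $\mathrm{Gr}_Q$, let $Z_c=\{y\in\mathrm{Gr}_H\cap\mathrm{Gr}_Q^c:n(y)=0\}$. It is open and closed in $\mathrm{Gr}_H\cap\mathrm{Gr}_Q^c$, and it has three further properties.

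(a) *$Z_c$ is closed in $\mathrm{Gr}_H$.* The function $\operatorname{val}\psi$ is locally constant on $\mathrm{Gr}_H$, while $\operatorname{val}\varpi$ is strictly larger on the boundary of $\mathrm{Gr}_Q^c$. So a boundary point of $Z_c$ would have $n(y)<0$.

(b) *$\mathsf q(Z_c)\subset\mathrm{Gr}_{H'^\circ}$.* If $n(y)=0$, then $x^{-1}H$ is an $\mathcal O$-point of $X\setminus D$. By Lemma 6.2, the image of $x$ in $L(\mathcal K)$ lies in $H'(\mathcal K)L(\mathcal O)=H'^\circ(\mathcal K)L(\mathcal O)$.

(c) *If $\nu\in\Lambda^\perp$ and $t^\nu\in\mathrm{Gr}_Q^c$, then $\mathrm{Gr}_H\cap\overline{\mathcal T_\nu}\subset Z_c$.* By Lemma 4.1, a point $y$ of the intersection lies in some $\mathcal T_{\nu'}\subset\mathrm{Gr}_Q^c$ with $\nu'\in\Lambda^\perp$. Take $x\in U^-(\mathcal K)t^{\nu'}$. Then every $f_\chi(x^{-1}x')$ is a unit. So $x^{-1}x'$ reduces into $B^-H$, and $n(y)=0$.

The Satake sheaf of $V|_{\check L}$ is $\mathsf q_*\mathsf p^!\mathrm{IC}_V$, up to a shift on each component. This identification is compatible with the weight spaces in (G1) [BR, §15]. By (a) and (b), restriction of cohomology with supports gives maps
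$$H^*(\mathrm{Gr}_{H'^\circ}\cap\mathrm{Gr}_L^c,\ \mathsf q_*\mathsf p^!\mathrm{IC}_V)\to H^*_{Z_c}(\mathrm{Gr}_H,i^*\mathrm{IC}_V)\to H^*(\mathrm{Gr}_H,i^*\mathrm{IC}_V)\xrightarrow{\xi}k.$$
Sum over $c$, and let $\xi'$ be an equivariant lift, which exists by Lemma 2.1.

Let $\nu\in\Lambda^\perp$, and represent a vector of $V(\nu)$ by a class supported on $\overline{\mathcal T_\nu}$. The corresponding class for $L$ is obtained by passing to the open subset $\overline{\mathcal T_\nu}\cap\mathrm{Gr}_Q^c$. By (c), this open subset contains all of $\overline{\mathcal T_\nu}\cap\mathrm{Gr}_H$, which lies in $Z_c$. So the two classes have the same image in $H^*(\mathrm{Gr}_H,i^*\mathrm{IC}_V)$. This proves the claim. ∎

### 6.3. Proof of Theorem B

By Propositions 4.3 and 6.3, $S$ contains $\check A$ and an adapted $\mathrm{SL}_2$ for every $\sigma\in\Sigma$. So $S\supset\check G_X$.

Let $W'=N_S(\check A)/\check A$. It acts faithfully on $\mathfrak a$ and contains $W_X$. Choose $\bar\theta\in\mathcal V$ with trivial stabilizer in $W'$, and let $w\in W'$. After multiplying $w$ on the left by an element of $W_X$, we may assume that $w\bar\theta\in\mathcal V$. Proposition 5.1, applied to $w$ and to $w^{-1}$, gives $w\bar\theta\preceq\bar\theta\preceq w\bar\theta$. So $w=1$, and therefore $W'=W_X$.

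The groups $\check G_X\subset S^\circ$ now have the same maximal torus and the same Weyl group. They have the same number of roots, so they are equal. Finally, $S=S^\circ N_S(\check A)=\check G_X$. Together with Proposition 4.3(2), this proves Theorem B, and with it Theorem A. ∎

## References

- [AGR] A. Ash, D. Ginzburg, S. Rallis, *Vanishing periods of cusp forms over modular symbols*, Math. Ann. 296 (1993).
- [BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Ring objects in the equivariant derived Satake category arising from Coulomb branches*, arXiv:1706.02112.
- [BFT] A. Braverman, M. Finkelberg, R. Travkin, *Relative Langlands duality and Koszul duality*, arXiv:2604.14085.
- [BLV] M. Brion, D. Luna, Th. Vust, *Espaces homogènes sphériques*, Invent. Math. 84 (1986).
- [BR] P. Baumann, S. Riche, *Notes on the geometric Satake equivalence*, arXiv:1703.07288.
- [BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.
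- [CN] T.-H. Chen, D. Nadler, *Real groups, symmetric varieties and Langlands duality*, arXiv:2403.13995.
- [FJ] S. Friedberg, H. Jacquet, *Linear periods*, J. reine angew. Math. 443 (1993).
- [GL] A. Genestier, V. Lafforgue, *Chtoucas restreints pour les groupes réductifs et paramétrisation de Langlands locale*, arXiv:1709.00978 (revised version).
- [GN] D. Gaitsgory, D. Nadler, *Spherical varieties and Langlands duality*, arXiv:math/0611323.
- [JR] H. Jacquet, S. Rallis, *Symplectic periods*, J. reine angew. Math. 423 (1992).
- [Kn] F. Knop, *Localization of spherical varieties*, Algebra Number Theory 8 (2014).
- [KS] F. Knop, B. Schalke, *The dual group of a spherical variety*, arXiv:1702.08264.
- [La] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).
- [LH] S. D. Li-Huerta, *Local-global compatibility over function fields*, arXiv:2301.09711.
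- [Lu1] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).
- [Lu2] D. Luna, *Adhérences d'orbite et invariants*, Invent. Math. 29 (1975).
- [Lu3] D. Luna, *Variétés sphériques de type A*, Publ. Math. IHÉS 94 (2001).
- [LW] S. Liu, Z. Wang, *Higher period integrals and derivatives of L-functions*, arXiv:2504.00275.
- [LX] W. Lu, G. Xi, *On the relative Langlands duality for* $\mathrm{Sp}_{2n}\backslash\mathrm{GL}_{2n+1}$, with an appendix by Z. Wang, arXiv preprint (2025).
- [LZ] V. Lafforgue, X. Zhu, *Décomposition au-dessus des paramètres de Langlands elliptiques*, arXiv:1811.07976.
- [MV] I. Mirković, K. Vilonen, *Geometric Langlands duality and representations of algebraic groups over commutative rings*, Ann. of Math. 166 (2007).
- [PWZ] A. Pollack, C. Wan, M. Zydor, *On the residue method for period integrals*, Duke Math. J. 170 (2021).
- [Ri] R. W. Richardson, *Conjugacy classes of n-tuples in Lie algebras and algebraic groups*, Duke Math. J. 57 (1988).
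- [RS] T. Richarz, J. Scholbach, *The motivic Satake equivalence*, Math. Ann. 380 (2021).
- [Sa] Y. Sakellaridis, *On the unramified spectrum of spherical varieties over p-adic fields*, Compos. Math. 144 (2008).
- [SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).
- [Ti] D. Timashev, *Homogeneous spaces and equivariant embeddings*, Springer, 2011.
- [Vi] E. B. Vinberg, *On invariants of a set of matrices*, J. Lie Theory 6 (1996).
- [W] Z. Wang, *Special cycle on Shtukas and categorical trace*, arXiv:2509.05526.
- [Xue] C. Xue, *Smoothness of cohomology sheaves of stacks of shtukas*, arXiv:2012.12833.
- [Yun] Z. Yun, *Special cycles for Shtukas are closed*, arXiv:2204.10980.
- [YZ] Z. Yun, X. Zhu, *Integral homology of loop groups via Langlands dual groups*, Represent. Theory 15 (2011).
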